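\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lA}{\lessapprox}
\newcommand{\D}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\mm}{\mathsf m}
\newcommand{\pp}{\mathsf p}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Radiation damping for kinks]{Radiation damping and uniform decay for kinks with an internal mode and long range nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{kinks, internal modes, long range nonlinearities, normal forms}

\begin{abstract}
We consider small compactly supported perturbations, without symmetry, of a one dimensional kink with an internal mode. The quadratic and cubic terms do not vanish at infinity, and the wave emitted by the mode interacts with itself at critical strength. Under spectral nondegeneracy conditions and a defocusing condition at the vacua, we prove for all time that the perturbation decays uniformly on the line at an algebraic rate, that the velocity converges, and that the mode obeys the $t^{-1/2}$ law of Manton and Merabet. Without the sign condition, and in particular for odd perturbations of the $\phi^4$ kink of size $\epsilon$, the estimates hold up to time $\epsilon^{-6+}$.
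\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the behavior, on the whole line and for large times, of solutions of
\begin{equation}\label{eq}
\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0
\end{equation}
that start near a kink. The potential $W$ is smooth. It has two vacua $\phi_-<\phi_+$, at which $W=W'=0$ and $W''=1$, and it is positive between them. The kink $K$ is the increasing static solution joining the vacua. The basic example is the $\phi^4$ model, with $W=\frac18(1-\phi^2)^2$ and $K=\tanh(x/2)$. For $u=\phi-K$ one finds
\[
\partial_t^2u+Lu=-\tfrac12W'''(K)u^2-\tfrac16W''''(K)u^3-\cdots,\qquad L=-\partial_x^2+W''(K).
\]

There are two main obstacles to proving that $u$ decays. The first is that free waves decay only like $t^{-1/2}$, so the quadratic and cubic terms are long range. For constant coefficients this was overcome in \cite{De,LS1}, building on the normal forms of \cite{Sh}. With the kink in view, Lindblad and Soffer \cite{LS2} and Sterbenz \cite{St} began the variable coefficient theory. It was developed in \cite{LLS,GP} and other works, and led to full asymptotics near the sine-Gordon kink \cite{LuS,CL}.

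The second obstacle is absent from those papers. The operator $L$ often has an eigenvalue $\lambda^2\in(0,1)$, an internal mode, which does not decay under the linear flow. If $2\lambda>1$, its second harmonic radiates, by the mechanism of \cite{Si,SW}. Manton and Merabet \cite{MM} predicted that its amplitude then decays like $t^{-1/2}$; see also \cite{BO}.

Virial methods prove convergence on bounded sets, without a rate. This was done for odd perturbations in \cite{KMM1,KM,CM1}, and recently without symmetry by Chen, Li and Yang \cite{CLY}, who also report independent work of Kowalczyk and Martel. Uniform decay and the damping law have been proved for all time only when the long range terms are absent. Kopylova and Komech \cite{KK} assume that the nonlinearity is very flat at the vacua. Chen, Diebou, Kairzhan and Pusateri \cite{CDKP} reach a quartic nonlinearity. Both treat odd perturbations of kinks. When the two obstacles occur together, the longest time scale we know of is due to Delort and Masmoudi \cite{DM}, who follow odd perturbations of size $\epsilon$ of the $\phi^4$ kink up to time $\epsilon^{-4+}$.

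We prove a global theorem with both obstacles present and with no symmetry. Write $\la f,g\ra=\int fg$, without conjugation, and let $P_c$ be the projection on the continuous spectrum of $L$. The hypotheses are as follows.
\begin{itemize}
\item[(H1)] The eigenvalues of $L$ are $0$ and $\lambda^2$, with $\frac12<\lambda<1$, and $Lf=f$ has no nonzero bounded solution. We fix a real $Y$ with $LY=\lambda^2Y$, $\|Y\|_{L^2}=1$.
\item[(H2)] (Fermi golden rule) With $\Theta=P_c(W'''(K)Y^2)$,
\[
\Gamma=\frac1{8\lambda}\Im\la\Theta,(L-4\lambda^2-i0)^{-1}\Theta\ra>0 .
\]
\item[(H3)] (Defocusing vacua) $\nu_\pm=\frac18W''''(\phi_\pm)-\frac5{24}W'''(\phi_\pm)^2>0$.
\end{itemize}
Small oscillations of $\ddot\phi+W'(\phi)=0$ about $\phi_\pm$ with energy $E$ have frequency $1+\nu_\pm E+O(E^2)$. The same number governs the logarithmic phase correction in \cite{De}.

We take smooth data
\begin{equation}\label{data}
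(\phi,\partial_t\phi)(t_0)=(K+u_0,u_1),\qquad \|u_0\|_{H^N}+\|u_1\|_{H^{N-1}}\le\epsilon,
\end{equation}
with $u_0,u_1$ supported in $|x|\le t_0-1$. The initial amplitude of the mode is $z_0=\la u_0,Y\ra+i\lambda^{-1}\la u_1,Y\ra$. As in \cite{De,LS2} we use the coordinates $x=\rho\sinh y$, $t=\rho\cosh y$. The kink will be located at $y=y_0(\rho)$, and
\[
s=\rho\,(y-y_0(\rho))
\]
is arc length along the hyperboloid, measured from the kink. The kink through the origin with velocity $\tanh y_0$ has trace and normal derivative
\[
K_\rho(s)=K(\rho\sinh(s/\rho)),\qquad \Pi_\rho(s)=\sinh(s/\rho)K'(\rho\sinh(s/\rho)).
\]
Let $\pi$ be the $\rho$ derivative of $\phi$ at fixed $y$. From now on $K,Y,L$ refer to the variable $s$. By Lemma \ref{orb} we can choose $y_0$ so that
\begin{equation}\label{dec}
\phi=K_\rho+z_1Y+\eta_1,\qquad \pi=\Pi_\rho+aK'+\lambda z_2Y+\eta_2,\qquad \eta_j=P_c\eta_j .
\end{equation}
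We put $z=z_1+iz_2$, $\eta=(\eta_1,\eta_2)$ and $b=\rho\dot y_0$.

\begin{thm}\label{main}
Assume {\rm(H1)--(H3)}. There are $N$ and $c>0$, and for each $t_0>1$ there are $\rho_0$ and $\epsilon_0>0$, such that for $\epsilon\le\epsilon_0$ the solution of \eqref{eq}, \eqref{data} satisfies, for all $\rho,T\ge\rho_0$ and $r>0$,
\begin{gather}
\|\partial_s\eta\|_{L^2}^2+\|\eta\|_{L^4}^4+\|\eta\|_{L^\infty}^3\lesssim\frac{\log\rho}\rho,\qquad |z|^2\lesssim\frac1\rho,\label{m1}\\
|b|\lesssim\rho^{-11/20},\qquad \int_T^{2T}\|\eta\|^2_{H^1(|s|\le r)}\,d\rho\le C_rT^{-11/20}.\label{m2}
\end{gather}
As $\rho\to\infty$, either $|z|^2=(\Gamma\rho)^{-1}+O(\rho^{-1-c})$ or $|z|^2=O(\rho^{-1-c})$. If $|z_0|\ge\kappa\epsilon$ for a fixed $\kappa>0$ and $\epsilon\le\epsilon_0(\kappa)$, then the first alternative holds, and
\begin{equation}\label{law}
|z(\rho)|^2=\frac{|z_0|^2}{1+\Gamma|z_0|^2\rho}\big(1+O(\epsilon^{c/3})\big),\qquad \rho\ge\epsilon^{-1/5}.
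\end{equation}
Finally, there is a curve $x_0(t)$ whose velocity has a limit $v_\infty$, such that for large $t$
\begin{equation}\label{cart}
\sup_{x\in\mathbb R}\Big|\phi(t,x)-K\Big(\frac{x-x_0(t)}{\sqrt{1-v_\infty^2}}\Big)\Big|\lesssim\Big(\frac{\log t}t\Big)^{1/4}.
\end{equation}
\end{thm}

\begin{thm}\label{foc}
Assume only {\rm(H1)} and {\rm(H2)}, or else let $W=\frac18(1-\phi^2)^2$ and let $u_0,u_1$ be odd. For every $0<\kappa'<1$, with constants depending on $\kappa'$, the assertions \eqref{m1}--\eqref{law} hold for $\rho,2T\le\epsilon^{-6+\kappa'}$.
\end{thm}

\begin{rem}
The hypotheses are open conditions, and they are satisfied by polynomials arbitrarily close to the $\phi^4$ potential in $C^3[-1,1]$. Take
\[
W=\frac{(1-\phi^2)^2(1-\beta\phi^2)}{8(1-\beta)}+(1-\phi^2)^4\phi^{2n}.
\]
It is proved in \cite{CLY} that the first term satisfies (H1) and (H2) for small $\beta>0$. The second term is $O(1/n)$ in $C^3[-1,1]$. Hence (H1) and (H2) persist for large $n$, by continuity of the Jost solutions, while $\nu_\pm=48-\frac32+O(\beta)$. By \cite{CLY} again, Theorem \ref{foc} applies without symmetry to the double sine-Gordon model with small positive parameter.
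\end{rem}

\begin{rem}
The $\phi^4$ model itself has $\nu_\pm=-\frac32$ and an even threshold resonance, and we do not obtain a global result for it. The $L^4$ bound in \eqref{m1} is that of a free wave, up to the logarithm. We do not expect the $L^\infty$ bounds to be sharp, and we do not determine the asymptotic phase of the radiation.
\end{rem}

\subsection{A heuristic description of the problem}
If $|z|^2\sim1/t$, the mode emits a wave of some velocity $v$ and of amplitude about $(t-x/v)^{-1}$. This profile is scale invariant for the cubic Schr\"odinger equation that governs the envelope, and its size does not depend on $\epsilon$. So it cannot be treated as a small solution.

We use instead an analogue of the pseudoconformal energy \cite{GV}, which needs a sign rather than smallness. On hyperboloids, after normal forms, it is
\[
\EE\approx\int\tfrac14|\partial_s\eta|^2+\tfrac{\nu}8|\eta|^4\,ds,\qquad \frac d{d\rho}(\rho\EE)\le C\rho|z|^4+\text{errors}.
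\]
This suggests \eqref{m1}. Two further difficulties arise.

First, five wave resonances prevent us from making the errors in $\dot\EE$ smaller than $\|\eta\|_{L^\infty}^3\EE$. The coefficient $\log\rho/\rho$ given by \eqref{m1} is too large for Gronwall's inequality. We gain a small power on average from an interaction Morawetz estimate.

Second, radiation of energy $1/\rho$ could excite the mode again if it returned to the kink. We show that the incoming waves are smaller by a power of $\rho$.

\subsection{The main theorems in bootstrap form}
Let $c=1/400$ for Theorem \ref{main}, and $c=\min(1/400,\kappa'/72)$ for Theorem \ref{foc}. We choose, in this order, $\delta\ll c$, then $M=\lceil20/\delta\rceil$, then $k=k(M)\ge10$ from Lemma \ref{mult}, then $N\ge100k/\delta$, then $\rho_0$ large, and last $\epsilon_0$. Implicit constants never depend on $\rho_0$ or $\epsilon$. We write
\[
X\lA X'\quad\text{if}\quad X\lesssim\rho^{C\delta}X'\ \text{ with an absolute constant }C.
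\]
Put $\|\eta\|_n=\|\eta\|_{H^n\times H^{n-1}}$ and
\[
\HH=\|\partial_s\eta\|_{L^2}^2+\|\eta\|_{L^4}^4,\quad h=\|\eta\|_{W^{k,\infty}},\quad \mm=\|\eta\|_{H^{k+2}(|s|\le\rho^{3\delta})}+\rho^{-10}.
\]
Throughout the paper we assume that on $[\rho_0,\rho_*]$
\begin{equation}\label{boot}
|z|^2+\HH\le\rho^{-1+\delta},\qquad |a|\le\rho^{-11/20},\qquad\|\eta\|_N\le1,
\end{equation}
where $\rho_*\le\epsilon^{-6+\kappa'}$ in the case of Theorem \ref{foc}. The letter $I$ denotes any subinterval of $[T,2T]\cap[\rho_0,\rho_*]$, with $T\ge\rho_0$. A function $r(\rho)$ is \emph{negligible} if $|\int_Ir|\lesssim T^{-1-c}$ for all $I$. Equality modulo negligible functions is written $\equiv$.

\begin{prop}\label{P1}
We have $\int_I\mm^2\lA\min(T^{-3/5},\epsilon^2+T^{-19})$ and $|a|+|b|\lA\rho^{-3/5}$.
\end{prop}
\begin{prop}\label{P2}
We have $\int_Ih^3\lesssim T^{-3c}$.
\end{prop}
\begin{prop}\label{P3}
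We have $\|\eta\|_N\le\frac12$.
\end{prop}
\begin{prop}\label{P4}
We have $\frac d{d\rho}|z|^2\equiv-\Gamma|z|^4$.
\end{prop}
\begin{prop}\label{P5}
There is a function $\EE$ with $\dot\EE+\EE/\rho\le C|z|^4+r$, where $r$ is negligible. It satisfies $\HH\lesssim\EE$ under {\rm(H3)}, and $\HH\lesssim\EE+C\epsilon^6$ in general.
\end{prop}
\begin{prop}\label{P6}
If $\epsilon^{-1/5}\le\rho\le\min(\rho_*,\epsilon^{-2+c})$, then $|z(\rho)|=|z_0|+O(\epsilon^{1+c/3})$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{main} and \ref{foc}]
The solution equals $K(x)$ for $|x|\ge t-1$. By the local theory, $|z|+|a|+\|\eta\|_N\to0$ at $\rho=\rho_0$ as $\epsilon\to0$. So \eqref{boot} holds initially, and the initial values of our energies can be ignored.

Let $Z(\rho)=|z(\rho_*)|^2+\Gamma\int_\rho^{\rho_*}|z|^4$. Summing Proposition \ref{P4} over dyadic intervals gives
\begin{equation}\label{Z}
\dot Z=-\Gamma|z|^4,\qquad |Z-|z|^2|\le C_0\rho^{-1-c}.
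\end{equation}
If $C>\max(2C_0,4/\Gamma)$, then $\dot Z<-C/\rho^2$ whenever $Z=C/\rho$. Hence $|z|^2\lesssim1/\rho$.

If $r$ is negligible, then $|\int_I\rho r|\lesssim T^{-c}$ by an integration by parts. So Proposition \ref{P5} gives $\rho\EE\le C\log\rho$, and $\HH\lesssim\log\rho/\rho$. With Propositions \ref{P1} and \ref{P3} this improves \eqref{boot}. By continuity, \eqref{boot} holds on the whole range. Since $\|\eta\|_{L^\infty}^3\lesssim\|\eta\|_{L^4}^2\|\partial_s\eta\|_{L^2}$, we have proved \eqref{m1} and \eqref{m2}.

Put $\beta=C_0\rho^{-1-c}/Z$, and suppose that $\beta(\rho_2)\le\frac12$ for some $\rho_2$. As long as $\beta\le1$, \eqref{Z} gives $\frac d{d\rho}Z^{-1}=\Gamma(1+O(\beta))$ and $\frac d{d\rho}Z^{-1}\le4\Gamma$. Therefore
\[
\beta(\rho)\le\beta(\rho_2)(\rho_2/\rho)^{1+c}+4C_0\Gamma\rho^{-c}<1 .
\]
It follows that for all later $\rho$
\[
Z(\rho)^{-1}=Z(\rho_2)^{-1}+\Gamma\rho+O(\rho_2+\rho^{1-c}).
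\]
With $\rho_*=\infty$ this proves the alternative. If $|z_0|\ge\kappa\epsilon$, take $\rho_2=\epsilon^{-2+c}$. Proposition \ref{P6} gives $\beta(\rho_2)\lesssim\epsilon^{c/2}$, and \eqref{law} follows.

By \eqref{m2}, $y_0=y_\infty+O(\rho^{-11/20})$. Let $x=x_0(t)$ be the curve $s=0$. Its velocity tends to $v_\infty=\tanh y_\infty$. We have $\rho\sinh(s/\rho)=x\cosh y_0-t\sinh y_0$, and for $|x|\le t/2$ the $x$ derivative of this function is $\cosh y_\infty+O(t^{-11/20})$. So $K_\rho$ differs from the kink in \eqref{cart} by $O(t^{-11/20})$. Also $z_1Y=O(t^{-1/2})$. Finally, integrate $\partial_s(\eta_1^2)$ from the nearer end of the line, and use \eqref{m1} and \eqref{orb1} below. This gives
\[
\eta_1^2\lesssim(\cosh y)^{-1/2}(\log\rho/\rho)^{1/2}\le(\log t/t)^{1/2},
\]
which proves \eqref{cart}.
\end{proof}

\section{Hyperbolic Coordinates and Modulation}

\subsection{The decomposition}

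\begin{lem}\label{orb}
The solution is global. For $\rho\ge\rho_0$ there is a smooth $y_0$ for which \eqref{dec} holds, with $|y_0|+|z|+|a|\lesssim\epsilon$ and
\begin{equation}\label{orb1}
\int\Big(\cosh y\;\eta_1^2+\frac{(\partial_s\eta_1)^2+\eta_2^2}{\cosh y}\Big)ds\lesssim\epsilon^2,\qquad \|\eta\|_{L^2}\lesssim\epsilon+\|\partial_s\eta_1\|_{L^2}.
\end{equation}
For odd data in the $\phi^4$ model, $y_0=a=0$.
\end{lem}
\begin{proof}
By orbital stability \cite{HPW,KMMV}, the solution is global and stays within $O(\epsilon)$ in $H^1\times L^2$ of a translate of $(K,0)$, whose center has speed $O(\epsilon)$. Let $U$ be the smooth square root of $2W$ that is positive between the vacua. The energy flux through the hyperboloid, minus the energy of $K$, is
\[
\frac12\int\Big((\pi-\tanh y\,\partial_s\phi)^2+\Big(\frac{d\phi}{dx}-U(\phi)\Big)^2\Big)dx\lesssim\epsilon^2 .
\]
Here the hyperboloid is parametrized by $x$, and $dx=\cosh y\,ds$.

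We integrate $d\phi/dx=U(\phi)+O_{L^2}(\epsilon)$ outward from a point $x_1=O(\epsilon\rho)$ where $\phi=K(0)$. The vacua are attracting in these directions, so $\|\phi-K(\cdot-x_1)\|_{H^1(dx)}\lesssim\epsilon$. If $\rho\sinh y_0=x_1$, the boosted kink is within $O(\epsilon)$ of $K(\cdot-x_1)$ in the same norms. By the implicit function theorem, a change of $y_0$ by $O(\epsilon/\rho)$ achieves $\la\phi-K_\rho,K'\ra=0$. The bounds follow.
\end{proof}

\subsection{The equations}
The $\rho$ derivative at fixed $y$ is $\D=\partial_\rho+(s/\rho-b)\partial_s$. Put $\D'=\D+1/\rho$. Then \eqref{eq} reads
\[
\D\phi=\pi,\qquad \D'\pi=\partial_s^2\phi-W'(\phi).
\]
For constant $y_0$ the pair $(K_\rho,\Pi_\rho)$ is a solution. So $u=\phi-K_\rho$ and $p=\pi-\Pi_\rho$ satisfy
\begin{equation}\label{up}
\D u=p+b\,\partial_sK_\rho,\qquad \D'p=\partial_s^2u-W'(K_\rho+u)+W'(K_\rho)+b\,\partial_s\Pi_\rho .
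\end{equation}
In exponentially weighted $C^n$ norms, $K_\rho=K+O(\rho^{-2})$ and $\Pi_\rho=sK'/\rho+O(\rho^{-3})$. We write
\begin{gather*}
\NN(s,u)=W'(K+u)-W'(K)-W''(K)u,\\
|\eta|_n=\|\la s\ra^{-M}\eta\|_n,\qquad |f|^*_n=\|\la s\ra^{2M}f\|_n,\qquad \pp=|z|+|a|+|\eta|_1 .
\end{gather*}
Pairing \eqref{up} with $K'$ and $Y$, and using $\la Y',Y\ra=0$, gives
\begin{equation}\label{mod}
|a+b|\lesssim(|a|+\rho^{-1})\pp,\qquad |\dot a|+|\dot z+i\lambda z|\lesssim(\pp+\rho^{-1})\pp .
\end{equation}
More precisely, with real constants $c_1,c_2$,
\begin{multline}\label{zeq}
\dot z+i\lambda z=\frac{\bar z}{2\rho}+\frac{ic_1a}\rho+ic_2a^2+a\Big\la\eta_1+\frac i\lambda\eta_2,Y'\Big\ra-\frac i\lambda\la\NN(s,u),Y\ra\\
+O\big(\rho^{-1}|\eta|_1+(|a|+\rho^{-1})(\pp+\rho^{-1})\pp\big).
\end{multline}
Applying $P_c$ to \eqref{up} gives
\begin{equation}\label{eta}
\D\eta_1=\eta_2+f_1,\qquad \D'\eta_2=-L\eta_1-\NN(s,\eta_1)+f_2 .
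\end{equation}
Every term in $f=(f_1,f_2)$ has an exponentially decaying coefficient. By Taylor's formula and Moser's inequality, for $1\le n\le N$,
\begin{equation}\label{f}
\begin{gathered}
f=-\tfrac12z_1^2(0,\Theta)+az_1\Phi_1+az_2\Phi_2+a^2\Phi_3+f',\\
|f'|_n^*\lesssim(\pp^2+\rho^{-1})\pp+(\pp+\rho^{-1})|\eta|_n .
\end{gathered}
\end{equation}
The $\Phi_j$ are fixed, smooth and exponentially decaying.

Let $\chi_++\chi_-=1$ be smooth, with $\chi_\pm$ supported in $\pm s\ge-1$. Put $v^\pm=\chi_\pm\eta$ and $\NN_\pm(v_1)=W'(\phi_\pm+v_1)-v_1$. Each $v=v^\pm$ solves the vacuum equation with a localized source:
\begin{equation}\label{v}
\begin{gathered}
\D v_1=v_2+g_1,\qquad\D'v_2=\partial_s^2v_1-v_1-\NN_\pm(v_1)+g_2,\\
|g|_n^*\lesssim|\eta|_n+(\pp+\rho^{-1})\pp .
\end{gathered}
\end{equation}

Since $\eta_j\perp K'$ and $K'>0$, we have $|\eta(s)|\lesssim\la s\ra^{1/2}\|\partial_s\eta\|_{L^2}$. So \eqref{boot}, \eqref{mod} and interpolation give
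\begin{equation}\label{basic}
\begin{gathered}
\|\partial_s\eta\|_{H^{k+2}}+\pp+\mm\lA\rho^{-1/2},\qquad\|\eta\|_{L^4}\lA\rho^{-1/4},\qquad h\lA\rho^{-1/3},\\
|b|\lesssim\rho^{-11/20},\qquad|\eta|_{k+2}\lesssim\mm .
\end{gathered}
\end{equation}
These bounds will be used without comment.

\subsection{The resolvent}
By (H1), the kernel of the resolvent satisfies
\begin{equation}\label{res}
|(L-\tau^2)^{-1}P_c(s,s')|\lesssim\la s\ra\la\tau\ra^{-1},\qquad\tau^2\notin[1,\infty).
\end{equation}
Indeed, the Jost solutions with $\xi^2=\tau^2-1$, $\Im\xi\ge0$, obey $|e^{\mp i\xi s}f_\pm|\lesssim1+\max(\mp s,0)$. In the absence of a resonance their Wronskian has modulus $\gtrsim\la\xi\ra$ away from the eigenvalues \cite{DT}. Near the eigenvalues one uses the maximum principle. For $\phi^4$ the same argument applies on odd functions, since the resonance is even.

Letting $\tau^2\uparrow1$ and using duality, we get $\|\la s\ra^{-2}f\|_{L^2}^2\lesssim\la(L-1)f,f\ra$ for real $f=P_cf$. Therefore
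\begin{equation}\label{coer}
\|\partial_sf\|_{L^2}^2\lesssim\la(L-1)f,f\ra .
\end{equation}

\section{Local decay estimates}

Here we prove Proposition \ref{P1}. We combine a virial identity in the form used in \cite{KMM1,KMM2} with a smoothing estimate, as in \cite{CM2}. The virial weight is cut off at a large scale $B$. We treat two cases at once:
\[
(B,E)=(T^{3/5},T^{-3/5})\qquad\text{or}\qquad(B,E)=(T,\epsilon^2+T^{-19}).
\]
Let $A=T^{3\delta}$, $\zeta=\sech(s/A)$ and $w=\zeta\eta_1$. With primes denoting $s$ derivatives, put
\[
\mathsf e=\int\zeta^2(\eta_1'^2+|\eta|^2),\qquad\mathsf l=\int e^{-|s|/2}\eta_1^2,\qquad J=\int_I\mathsf e .
\]
Interpolation with $\|\eta\|_N\le1$ gives $\|\eta\|_{H^{k+2}(|s|\le2A)}\lA\mathsf e^{1/2}+T^{-10}$. So it suffices to show $J\lA E$. Call a term \emph{admissible} if its integral over $I$ is
\[
\lA E+E^{1/2}J^{1/2}+T^{-1/4}J .
\]
We have
\begin{equation}\label{Eb}
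|z|^2+a^2+\int\zeta(\eta_1'^2+|\eta|^2)+\int e^{-|s|/B}\big(|\eta_1'\eta_2|+B^{-1}|\eta|^2\big)\lA E .
\end{equation}
In the first case this follows from H\"older's inequality, the largest term being $B^{1/4}T^{-3/4}$. In the second it follows from \eqref{orb1}. By \eqref{f}, $|f|_1^*\lA T^{-1/2}(E+\mathsf e)^{1/2}$. Thus $|\eta|_1|f|_1^*$ and $(|f|_1^*)^2$ are admissible.

\subsection{The virial identity}
Let $\varphi=A\tanh(s/A)-A\tanh(s/B)$, so that $|\varphi|\le|s|$ and $|\varphi|+|s\varphi'|\lesssim Ae^{-|s|/B}$. Put
\[
\mathcal I=-\int(\varphi\eta_1'+\tfrac12\varphi'\eta_1)\eta_2,\qquad\mathcal G(s,u)=\int_0^u\NN(s,u')\,du' .
\]
Then $|\mathcal I|\lA E$, and \eqref{eta} gives
\begin{multline*}
\dot{\mathcal I}=\int\varphi'\eta_1'^2-\tfrac14\varphi'''\eta_1^2+\varphi'(\tfrac12\eta_1\NN-\mathcal G)
+b\int(\varphi'\eta_1'+\tfrac12\varphi''\eta_1)\eta_2\\
+\frac1\rho\int\big((\varphi-s\varphi')\eta_1'-\tfrac12s\varphi''\eta_1\big)\eta_2+O(\mathsf l+|\eta|_1|f|_1^*).
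\end{multline*}
The terms with $b$ and $1/\rho$ are admissible by \eqref{Eb}.

Consider the contribution of $A\tanh(s/B)$ to the first integral. If $B=T$, it is $\lA\epsilon^2/T$ by \eqref{orb1}. If $B=T^{3/5}$, it is $\lA E/T$, except for a multiple of
\[
\frac AB\int\sech^2(s/B)\,W'''(K)\eta_1^3 .
\]
By \eqref{eta}, $\eta_1^3=-\D(\eta_1^2\eta_2+\frac23\eta_2^3)$ up to terms of $L^1$ norm $\lA T^{-1}$. For example, $\|\,|\eta|^2\eta_1''\|_{L^1}\le\|\eta\|_{L^4}^2\|\eta_1''\|_{L^2}$. Since $\|\eta\|_{L^3}^3\lA T^{-1/2}$, an integration by parts shows that this term too is admissible.

Now consider $A\tanh(s/A)$. Its quadratic contribution is
\[
\int w'^2-\frac1{2A^2}\int\zeta^2w^2\ge(1-\log2)\|w'\|_{L^2}^2-\frac2Aw(0)^2 .
\]
Here we used $|w(s)-w(0)|^2\le s\int_0^sw'^2$ and $\int_0^\infty x\sech^2x\,dx=\log2$. Also $w(0)^2\lesssim\|w'\|_{L^2}^2+\mathsf l$. The nonlinear contribution is $O(P)$, where $P=\int\cosh(s/A)|w|^3$. As in \cite{KMM2}, an integration by parts gives
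\[
P\le3A\|w'\|_{L^2}\|\eta_1\|_{L^\infty}^{1/2}P^{1/2},\qquad\text{so}\qquad P\lA T^{-1/3}\|w'\|_{L^2}^2 .
\]
Altogether,
\begin{equation}\label{v1}
\int_I\|w'\|_{L^2}^2\lesssim\int_I(\mathsf l+\text{admissible}).
\end{equation}

\subsection{The smoothing estimate}
Suppose that $\partial_\rho\psi_1=\psi_2+r_1$ and $\partial_\rho\psi_2=-L\psi_1+r_2$ on $I$, with zero initial data. Extend $r$ by zero and take the Fourier--Laplace transform in $\rho$. By \eqref{res} and Plancherel's theorem,
\[
\|\la s\ra^{-2}P_c\psi_1\|_{L^2_{\rho,s}}\lesssim\|r\|_{L^1_sL^2_\rho}.
\]
We apply this to $\chi(s/A)\eta$, where $\chi$ is even, equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. We also cut off in the first unit of time, which costs $\lA E$ in the squared norms. The discrete part of $\chi(s/A)\eta_1$ is $O(T^{-10})$.

The transport terms, $\eta_2/\rho$, $\NN$ and $f$ give admissible contributions. What remains is $[\partial_s^2,\chi(s/A)]\eta_1$. Its squared norm is
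\[
\lesssim A\int_I\int_{|s|\le2A}(A^{-2}\eta_1'^2+A^{-4}\eta_1^2)\lesssim A^{-1}\int_I(\|w'\|_{L^2}^2+\mathsf l).
\]
Hence $\int_I\mathsf l\lesssim A^{-1}\int_I(\|w'\|_{L^2}^2+\mathsf l)$, up to admissible terms. With \eqref{v1}, this shows that $\|w'\|_{L^2}^2+\mathsf l$ is admissible.

Splitting at $|s|=A^2$, we find
\[
\int\zeta^2(\eta_1'^2+\eta_1^2)\lesssim A^4(\|w'\|_{L^2}^2+\mathsf l)+T^{-20}.
\]
So the left side is admissible. Then $\frac d{d\rho}\int\zeta^2\eta_1\eta_2$ equals $\int\zeta^2\eta_2^2$ up to admissible terms. Thus $\mathsf e$ is admissible, which means that $J\lA E$.

\subsection{The velocity}
Conservation of momentum reads
\[
(\D'+\rho^{-1})(\pi\phi')=\partial_s\big(\tfrac12\pi^2+\tfrac12\phi'^2-W(\phi)\big).
\]
So $\mathcal P=\int\chi(s/\rho^\delta)\pi\phi'$ satisfies $\dot{\mathcal P}+\mathcal P/\rho=O(\mm^2)$. By \eqref{dec}, $|\mathcal P-a\|K'\|_{L^2}^2|\lA\rho^{-1}$. Integrating, we get $|a|\lA\rho^{-3/5}$, and \eqref{mod} gives the same bound for $b$. This proves Proposition \ref{P1}.

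\section{Decay estimates in $L^\infty$}

Here we prove Proposition \ref{P2}. In the case of Theorem \ref{foc} it is immediate. By \eqref{orb1}, $h^2\lA(\epsilon+T^{-1/2})T^{-1/2}$. Hence $\int_Ih^3\lA\epsilon^{3/2}T^{1/4}+T^{-1/2}$, and $\epsilon\le T^{-1/(6-\kappa')}$.

Now assume (H3). We use an interaction Morawetz functional \cite{CGT,PV}; see \cite{IT} for its use together with normal forms. Fix $v=v^\pm$ and $\nu=\nu_\pm$, and write $\mathcal W=W(\phi_\pm+v_1)$. Let $O_q(X)$ denote a function whose $L^q_s$ norm is $\lA X$. Put
\[
e=\tfrac12(v_2^2+v_1'^2)+\mathcal W,\qquad j=-v_2v_1',\qquad S=\tfrac12(v_2^2+v_1'^2)-\mathcal W .
\]
Then $e,S=O_2(T^{-1/2})$ and $j=O_{4/3}(T^{-3/4})$. By \eqref{v},
\begin{equation}\label{laws}
\begin{aligned}
\D'e+\partial_sj&=-S/\rho+O_1(\mm^2+T^{-2}),\\
\D'j+\partial_sS&=-j/\rho+O_1(\mm^2+T^{-2}).
\end{aligned}
\end{equation}
In this section $w=(1-\partial_s^2)^{-1}v_2$ and $\Psi=v_1+iw$.

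\begin{lem}\label{stress}
Let $S_+=\frac12|\Psi'|^2+\frac12w''^2+\frac\nu8|\Psi|^4$. There is $G=O_2(T^{-1/2})$ with
\[
S=S_++\D'G+\partial_sO_{4/3}(T^{-3/4})+O_1(T^{-4/3}+\mm^2)+O_2(T^{-3/2}).
\]
\end{lem}
\begin{proof}
The range of $v_2\partial_{v_1}-v_1\partial_{v_2}$ on polynomials consists of those with zero angular mean. So there is a polynomial $G_0=\frac12v_1v_2+O(|v|^3)$ with
\[
(v_2\partial_{v_1}-\mathcal W'\partial_{v_2})G_0=\tfrac12v_2^2-\mathcal W-\alpha|v|^4+O(|v|^5)
\]
for some constant $\alpha$. To find $\alpha$, average over the periodic orbit with action $\mathsf a$ and energy $E(\mathsf a)=\mathsf a+\frac\nu2\mathsf a^2+\cdots$. The mean of $\frac12v_2^2-\mathcal W$ is $\mathsf aE'(\mathsf a)-E(\mathsf a)$, so $\alpha=\nu/8$.

Modulo the errors in the statement, \eqref{v} and an integration by parts in $v_1''\,\partial_{v_2}G_0$ now give
\[
S=\D'G_0+v_1'^2+\tfrac\nu8|v|^4 .
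\]
Modulo the same errors, $|v|^4=|\Psi|^4$, since $v_2=w-w''$, and
\[
\D'(v_1'w')=v_2'w'-v_1'^2=w'^2+w''^2-v_1'^2 .
\]
We take $G=G_0-\frac12v_1'w'$.
\end{proof}

Let $\theta\ge0$ be an even bump function of integral one, positive on $[-1,1]$, and let $\theta_r=r^{-1}\theta(\cdot/r)$. Put
\[
\ell=T^{11/25},\qquad B=T^{3/5},\qquad [f]=\theta_\ell*f .
\]
Let $\mathsf k$ be the odd function with $\mathsf k'=\theta_\ell*\theta_\ell-\theta_B$. Then
\begin{gather*}
\|\mathsf k\|_{L^q}+\|s\mathsf k'\|_{L^q}\lesssim B^{1/q},\qquad\|\mathsf k'\|_{L^1}+\|s\mathsf k''\|_{L^1}\lesssim1,\\
\|\mathsf k'\|_{L^2}\lesssim\ell^{-1/2},\qquad\|\mathsf k''\|_{L^{4/3}}\lesssim\ell^{-5/4}.
\end{gather*}
For any kernel $\mathsf k$ we have
\begin{equation}\label{bil}
\frac d{d\rho}\la f,\mathsf k*g\ra=\la\D'f,\mathsf k*g\ra+\la f,\mathsf k*\D'g\ra+\rho^{-1}\la f,(s\mathsf k')*g\ra .
\end{equation}

Let $\mathcal J=\la j,\mathsf k*e\ra$. By Young's inequality, $|\mathcal J|\lA B^{3/4}T^{-5/4}=T^{-4/5}$. Also $\|\mathsf k*e\|_{L^\infty}+\|\mathsf k*j\|_{L^\infty}\lA T^{-1/5}$. Write $\simeq$ for equality up to terms whose integral over $I$ is $\lA T^{-4/5}$. By \eqref{laws}, \eqref{bil} and Proposition \ref{P1},
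\[
0\simeq\dot{\mathcal J}\simeq\la S,\mathsf k'*e\ra-\la j,\mathsf k'*j\ra .
\]
We insert Lemma \ref{stress}. By \eqref{bil} with the kernel $\mathsf k'$, the term $\D'G$ gives $\simeq\la G,\mathsf k''*j\ra$. This term and the $\partial_s$ term are both $\lA\ell^{-5/4}T^{-5/4}=T^{-9/5}$. The last two errors give $\lA\ell^{-1/2}T^{-1/2}(T^{-4/3}+\mm^2)+T^{-2}$. So we may replace $S$ by $S_+=O_1(T^{-1})$. After that, $\theta_B$ contributes $\lA B^{-1/2}T^{-3/2}=T^{-9/5}$. Hence
\[
\int[S_+][e]-[j]^2\,ds\simeq0 .
\]
Next, $e=\frac12|\Psi|^2+O_{4/3}(T^{-3/4})$, and
\[
j=\tfrac12\Im(\bar\Psi\Psi')-\tfrac12(v_1w)'+w''v_1' .
\]
The error in $e$ contributes $\lA\ell^{-3/4}T^{-7/4}$. The last two terms of $j$ add $O_2(\ell^{-1}T^{-1/2})$ to $[j]=O_2(\ell^{-1/4}T^{-3/4})$, so they contribute $\lA T^{-9/5}$. Finally, $[\Im\bar\Psi\Psi']^2\le[|\Psi|^2][|\Psi'|^2]$ by the Cauchy--Schwarz inequality. Since $\nu>0$, we conclude that
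\begin{equation}\label{IM}
\int_I\int[|\Psi|^4][|\Psi|^2]\,ds\,d\rho\lA T^{-4/5}.
\end{equation}

Let $\mu=\|\Psi\|_{L^\infty}$. Since $\|\Psi'\|_{L^2}\lA T^{-1/2}$, we have $|\Psi|\ge\mu/2$ on an interval of length $d=\mu^2T^{1-C\delta}\le\ell$. So the inner integral in \eqref{IM} is $\gtrsim\mu^6d^2/\ell$. It follows that $\int_I\mu^{10}\lA T^{-59/25}$, and by H\"older's inequality
\[
\int_I\mu^3\lA T^{-1/125}.
\]
As $h\lesssim\sum_\pm\|\Psi^\pm\|_{L^\infty}+\|\partial_s\eta\|_{H^{k+2}}$ and $3c<1/125$, Proposition \ref{P2} follows.

\section{Multilinear Forms and Normal Forms}

Let $D=-i\partial_s$ and $\omega=(1+D^2)^{1/2}$. We also write $\omega(\xi)=\la\xi\ra$. For $V=v_1+i\omega^{-1}v_2$, equation \eqref{v} becomes
\begin{equation}\label{V}
\partial_\rho V=X(V)+b\,\partial_sV-\rho^{-1}\Lambda V+G,\qquad G=g_1+i\omega^{-1}g_2,
\end{equation}
where
\[
X(V)=-i\omega V-i\omega^{-1}\NN_\pm(\Re V),\qquad\Lambda V=s\partial_sV+\tfrac12\omega^{-2}(V-\bar V).
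\]
Let $X_j$ be the term of degree $j$ in the Taylor expansion of $X$, and $X_{\ge j}$ the remainder after degree $j-1$. In this section we construct almost conserved quantities for $X$.

\subsection{Multilinear forms}
Put $\hat V^+=\hat V$ and $\hat V^-=\overline{\hat V}$. A \emph{form} of degree $j\ge3$ and order $r\ge0$ is a real valued functional
\[
F(V)=\sum_{\iota\in\{\pm\}^j}\int_{\sum\iota_l\xi_l=0}\sigma_\iota(\xi)\prod_l\hat V^{\iota_l}(\xi_l),\qquad|\partial^\alpha\sigma_\iota|\lesssim\mu_1^r\mu_3^{c_\alpha}.
\]
Here $\mu_1\ge\mu_2\ge\cdots$ are the $\la\xi_l\ra$ in decreasing order. The symbols are symmetric under permutations of the pairs $(\iota_l,\xi_l)$. This class is in the spirit of \cite{DS}. In our constructions the exponents $c_\alpha$ are absolute, and in particular do not depend on $r$. A form is \emph{flat} if its symbols and their gradients vanish at $\xi=0$.

\begin{lem}\label{mult}
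There is $k=k(M)$ such that the polarization of a form of order $2n$ satisfies
\[
|F(V_1,\dots,V_j)|\lesssim\sum_{p\ne q}\|V_p\|_{H^n}\|V_q\|_{H^n}\prod_{l\ne p,q}\|V_l\|_{W^{k,\infty}} .
\]
In each term on the right one may insert weights $\la s\ra^{M_l}$, with $\sum M_l=0$ and $|M_l|\le2M$. If $F$ is flat, the unweighted bound holds with $\|\partial_sV\|_{H^{n-1}}$ in place of $\|V\|_{H^n}$.
\end{lem}
\begin{proof}
Decompose each factor into smooth frequency pieces of unit length. On each product of pieces, $F$ has a translation invariant kernel. Multiplied by any fixed power of the distance to the diagonal, the kernel has $L^1$ norm $\lesssim\mu_1^{2n}\mu_3^C$ in the difference variables. This allows the weights.

Put the two highest frequencies in $L^2$ and the others in $L^\infty$. The latter gain $\mu_3^{-k}$. The two highest frequencies agree, up to sign, to within $O(\mu_3)$. So Schur's test sums the pieces.

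If $F$ is flat, write its part with bounded frequencies as $\sum_{p\ne q}\xi_p\xi_q\sigma_{pq}$, using $\sum\iota_l\xi_l=0$. In the remaining part the two highest frequencies exceed $1$.
\end{proof}

Translation invariance gives $dF(V)\partial_sV=0$. The form $dF(V)s\partial_sV$ has symbols $(\xi\cdot\partial_\xi-1)\sigma_\iota$. So $dF(V)\Lambda V$ has order $r+1$, and it is flat if $F$ is.

\subsection{Normal forms}

\begin{prop}\label{NF}
Let $m$ be real and smooth, with all derivatives $O(\la\xi\ra^{2n})$, and let $F_2=\frac12\la m(D)V,\bar V\ra$. Suppose that either {\rm(a)} $m=O(\xi^4)$ at $\xi=0$, or {\rm(b)} $m=\frac12\xi^2\omega^2$ and $n=2$. Then there is a finite sum $F$ of forms of order $2n-1$ such that, for $\|V\|_{W^{k,\infty}}\le1$,
\begin{equation}\label{nf}
|dF_2X_{\ge2}+dF\,X|\lesssim\|V\|_{W^{k,\infty}}^3\big(\|\partial_sV\|_{H^{n-1}}^2+\|V\|_{L^4}^4\big).
\end{equation}
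In case {\rm(a)}, $F$ is flat. In case {\rm(b)}, $F-\frac{\nu_\pm}8\int|V|^4$ is a sum of flat forms and of integrals of homogeneous polynomials of degrees $5$ and $6$.
\end{prop}
\begin{proof}
We construct $F=F_3+F_4+\cdots$ with real symbols. The terms of degree $j$ on the left of \eqref{nf} are
\[
dF_jX_1+R_j,\qquad R_j=\sum_{2\le i<j}dF_iX_{j+1-i}.
\]
Substituting $X_l$, $l\ge2$, replaces one frequency by a signed sum of frequencies and multiplies by an imaginary multiple of $\omega^{-1}$. The old $\mu_1,\mu_3$ are bounded by constant multiples of the new ones. So $R_j$ is a form of order $2n-1$ with imaginary symbols $r_\iota$. As it is real valued,
\begin{equation}\label{odd}
r_{-\iota}=-r_\iota .
\end{equation}
The symbols of $dF_jX_1$ are $-i\Omega\sigma_\iota$, where $\Omega=\sum\iota_l\omega(\xi_l)$. For $j=3,4$ we set $\sigma_\iota=r_\iota/(i\Omega)$. We must check that this preserves the order.

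If $\sum\iota_l\ne0$, then $|\Omega|\gtrsim1/\mu_3$. This follows from
\[
\omega(\xi)+\omega(\xi')-\omega(\xi+\xi')\ge\omega(\xi)-|\xi|\ge\frac1{2\omega(\xi)} .
\]
All derivatives of $\Omega$ are bounded, so this case is done.

Let $\iota=(+,+,-,-)$, $p=\xi_1-\xi_3$ and $q=\xi_1-\xi_4$. By \eqref{odd} and symmetry, $r_\iota$ vanishes when $pq=0$. So $r_\iota/(pq)$ is smooth, and it obeys the symbol bounds with an extra factor $\la p\ra^{-1}\la q\ra^{-1}$. Also
\[
\Omega=pq\,\Omega_1,\qquad\Omega_1=\int_0^1\!\!\int_0^1\omega''(\xi_1-\theta p-\theta'q)\,d\theta\,d\theta' .
\]
At two corners of the square the argument of $\omega''$ has size at most $\mu_3$. Integrating near the segment that joins them gives $\Omega_1\gtrsim\mu_3^{-3}(1+|p|+|q|)^{-1}$. Since $|\omega^{(l+2)}|\lesssim\omega''$, we also have $|\partial^\alpha\Omega_1|\lesssim\Omega_1$. So the order is again preserved.

In case (a) the symbols of $R_3,F_3,R_4$ are $O(|\xi|^4)$, so $F_4$ is flat. We take $F=F_3+F_4$. The remainder is $dF_2X_{\ge4}+dF_3X_{\ge3}+dF_4X_{\ge2}$. Then \eqref{nf} follows from Lemma \ref{mult} and Moser's inequality $\|\partial_sX_{\ge l}\|_{H^{n-1}}\lesssim\|V\|_{L^\infty}^{l-1}\|\partial_sV\|_{H^{n-1}}$.

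In case (b) all symbols are even in $\xi$, so a form is flat as soon as its symbols vanish at $0$. Thus $F_3$ is flat, and $F_4-\alpha\int|V|^4$ is flat for some $\alpha$. For $j=5,6$ we choose constant symbols with $i\Omega(0)\sigma_\iota=r_\iota(0)$. This is possible because \eqref{odd} gives $r_\iota(0)=0$ when $\sum\iota_l=0$. The remainders of degrees $5$ and $6$ are then flat. Those of higher degree either come from a flat form or are bounded by $\int|V|^7$. This proves \eqref{nf}.

It remains to compute $\alpha$. Let $\mathcal B$ be Shatah's quadratic normal form, defined by $X_2+d\mathcal B\,X_1=-i\omega\mathcal B$. Then $F_3=dF_2(V)\mathcal B$, and
\[
R_4=dF_2(V)\,\mathcal C-d(F_2\circ\mathcal B)X_1,\qquad\mathcal C=X_3+d\mathcal B\,X_2 .
\]
The second term contributes the flat form $F_2\circ\mathcal B$ to $F_4$. At zero frequency, $\mathcal C$ is the cubic term of the oscillator $\ddot\phi+W'(\phi)=0$ after its quadratic term has been removed. Its resonant part is therefore $-\frac{i\nu}2|V|^2V$, where $\nu=\nu_\pm$. So, to second order in $\xi$, the $(+,+,-,-)$ part of the first term is
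\[
\Re\int\tfrac{i\nu}4\,\bar V''|V|^2V=-d\Big(\frac\nu8\int|V|^4\Big)\big(\tfrac i2V''\big).
\]
Hence $\alpha=\nu/8$.
\end{proof}

\section{Energy Estimates}

Let $V=V^\pm$, and let $F$ be given by Proposition \ref{NF}. By \eqref{V},
\begin{equation}\label{dF}
\frac d{d\rho}F(V)+dF_2(V)X_{\ge2}(V)=-\rho^{-1}dF(V)\Lambda V+r .
\end{equation}
The error $r$ consists of the expression in \eqref{nf} and of $dF(V)G$. We bound the latter by the weighted form of Lemma \ref{mult} and \eqref{v}. For $n\le3$, Propositions \ref{P1} and \ref{P2} give
\begin{equation}\label{rlow}
|r|\lA h^3\rho^{-1}+\rho^{-1/2}\mm^2,\qquad\int_I|r|\lA T^{-1-3c}.
\end{equation}
For $n=N$ we get
\begin{equation}\label{rhigh}
|r|\lA h^3+\rho^{-1/3}(|\eta|_N^2+\rho^{-2}).
\end{equation}
In case (a), moreover, $|F|+|dF\,\Lambda V|\lesssim h\|\partial_sV\|_{H^{n-1}}^2$. We shall also use
\begin{equation}\label{split}
\NN(s,\eta_1)=\sum_\pm\NN_\pm(v_1^\pm)+\NN',\qquad|(0,\NN')|_n^*\lesssim|\eta|_1|\eta|_n .
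\end{equation}

\subsection{The highest derivatives}

\begin{proof}[Proof of Proposition \ref{P3}]
Let $\varphi$ be odd, with $\varphi'$ a multiple of $\la s\ra^{-2M}$ and $\varphi(\infty)=\frac12$. With $\psi=\partial_s^{N-1}\eta$, put
\[
Q=\int\tfrac12(\psi_1'^2+\psi_1^2+\psi_2^2)+\varphi\,\psi_1'\psi_2 .
\]
At $\pm\infty$ this is the form $F_2$ with $m=\xi^{2N-2}(\omega^2\mp\frac12\xi\omega)$. Let $F^\pm$ be the corresponding corrections, from case (a). We compute $\dot Q$ from \eqref{eta}.

The free equation gives $-\frac12\int\varphi'(\psi_1'^2+\psi_2^2-\psi_1^2)$. The potential gives $O(|\eta|_N|\eta|_{N-1})$. The $b$ term and $f$ obey \eqref{rhigh}. The terms with $1/\rho$ give
\[
-\frac1\rho\int\frac{2N-1}2(\psi_1'^2+\psi_2^2)+\frac{2N-3}2\psi_1^2+\big((2N-1)\varphi-s\varphi'\big)\psi_1'\psi_2\le0 .
\]
By \eqref{split}, the nonlinear term is $\sum_\pm dF_2^\pm(V^\pm)X_{\ge2}(V^\pm)$, with an error
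\[
\lesssim h\|\la s\ra^{1-M}\eta\|_N^2\lA\rho^{-1/3}(|\eta|_N^2+\rho^{-2}).
\]
We now add \eqref{dF} and interpolate $|\eta|_{N-1}$ between $|\eta|_N$ and $|\eta|_1$. The negative term absorbs all multiples of $|\eta|_N^2$, and we obtain
\[
\frac d{d\rho}\Big(Q+\sum_\pm F^\pm(V^\pm)\Big)\le C\rho^{C\delta}\big(\mm^2+h^3+\rho^{-4/3}\big).
\]
Hence $Q\lesssim\rho_0^{-c}$. The $L^2$ norm of $\eta$ is small by \eqref{orb1}, and the result follows.
\end{proof}

\subsection{Incoming waves}
We work to the right of the kink, with $V=V^+$. The left side is symmetric. The second harmonic has wave number $\xi_0=\sqrt{4\lambda^2-1}$. Let $\mathfrak n(\xi)$ be $|\xi|^3$ times a smooth nonincreasing cutoff, equal to $1$ for $\xi\le-\frac34\xi_0$ and to $0$ for $\xi\ge-\frac12\xi_0$. Put
\[
R=\rho^\delta,\qquad\theta=\frac12\Big(1+\tanh\frac{s-R^2}R\Big),\qquad\mathsf s=\sech\frac{s-R^2}R .
\]

\begin{lem}\label{inc}
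We have $\int_I\|\mathsf s\,\mathfrak n(D)V\|_{L^2}^2\lA T^{-1-3c}$.
\end{lem}
\begin{proof}
Let $\psi=\mathfrak n(D)(V+\frac i{4\rho}\omega^{-3}\bar V)$. The correction is $O_2(\rho^{-3/2})$, and it removes the term $\bar V$ in $\Lambda V$. By \eqref{V},
\begin{multline*}
\partial_\rho\psi=-i\omega\psi+(b-s/\rho)\partial_s\psi-\rho^{-1}\big(\xi\mathfrak n'+\tfrac12\omega^{-2}\mathfrak n\big)(D)V\\
+\mathfrak n(D)X_{\ge2}+\tilde G+O_2(\rho^{-11/6}),
\end{multline*}
where $\|\la s\ra^{2M}\tilde G\|_{L^2}\lesssim1$. We differentiate $Q=\frac12\int\theta|\psi|^2$.

The identity $\tanh x-\tanh x'=\sinh(x-x')\sech x\sech x'$ gives, as in \cite{Ka},
\[
i[\omega,\theta]=\tfrac12\,\mathsf s\,\big(\Im\omega(\cdot+i/R)\big)(D)\,\mathsf s .
\]
This multiplier is bounded, and it is $\le-c'/R$ for $\xi\le-\xi_0/4$, with $c'>0$. The part of $\mathsf s\psi$ at other frequencies is $O_2(\rho^{-10})$. So the term $-i\omega\psi$ contributes at most $-\frac{c'}{4R}\|\mathsf s\psi\|_{L^2}^2+C\rho^{-10}$.

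The source $\tilde G$ contributes $O(\rho^{-10})$, because $\theta$ is exponentially small in $R$ for $s\le R^2/2$. The transport term and $\partial_\rho\theta$ contribute $Q/\rho$, with an error $\lA\rho^{-1/2}\mm^2$.

In the two remaining terms we replace $\theta$ by $1$. This costs $\lA\rho^{-1/2}\mm^2$, since $v^+$ is supported in $s\ge-1$ and the kernels of our multipliers decay rapidly. As $\xi\mathfrak n'\ge3\mathfrak n\ge0$, the $1/\rho$ term is then at most $-6Q/\rho$, with an error $\lA\rho^{-3}$. The nonlinear term becomes $dF_2X_{\ge2}$ with $m=\mathfrak n^2$, with an error $\lA\rho^{-7/3}$.

By \eqref{dF} and \eqref{rlow} we obtain
\[
\frac d{d\rho}(Q+F)+\frac5\rho(Q+F)+\frac{c'}{4R}\|\mathsf s\psi\|_{L^2}^2\le r,
\]
where $\int_I|r|\lA T^{-1-3c}$ and $|F|\lA\rho^{-4/3}$. This gives first $Q\lA\rho^{-1-3c}$, and then the lemma.
\end{proof}

\section{The resonant terms}

By Proposition \ref{P1}, any function of size
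\begin{equation}\label{neg}
\lA\rho^{-1/2}\mm^2+\rho^{-3/2}\mm+\rho^{-41/20}
\end{equation}
is negligible. So is the derivative of a function of size $\lA\rho^{-4/3}$. The terms that are quadratic in $(z,a)$ and linear in $\eta$ are not of this kind. We compute them by testing \eqref{eta} against a truncated outgoing solution; compare the functionals in \cite{KMM1,KM}.

\begin{lem}\label{avg}
Let $\Phi=P_c\Phi$ be smooth and exponentially decaying, with its derivatives, and odd in the $\phi^4$ case. Let $q$ be a quadratic monomial in $z,\bar z,a$. Then $q\la\eta_j,\Phi\ra\equiv C|z|^4$ for a constant $C=C(q,j,\Phi)$, which vanishes if $q$ contains $a$. Moreover
\begin{equation}\label{fgr}
\bar z^2\la\eta_1,\Phi\ra\equiv-\tfrac18|z|^4\la\Theta,(L-4\lambda^2-i0)^{-1}\Phi\ra .
\end{equation}
\end{lem}
\begin{proof}
By \eqref{mod}, $|\dot q+i\tau q|\lA\rho^{-3/2}$ for some $\tau\in\{0,\pm\lambda,\pm2\lambda\}$. Differentiating $q\la\eta_1,\Phi\ra$ gives $q\la\eta_2,\Phi\ra\equiv i\tau q\la\eta_1,\Phi\ra$. So we may take $j=1$. By conjugation we may exclude $q=z^2$.

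Let $\psi=(L-\tau^2-i0)^{-1}\Phi$, and $\vartheta(s)=1-\theta(s)-\theta(-s)$. We differentiate $q\la\eta_2+i\tau\eta_1,\vartheta\psi\ra$. By \eqref{eta}, \eqref{f} and \eqref{neg},
\begin{equation}\label{test}
q\la\eta_1,\Phi\ra\equiv-\tfrac12qz_1^2\la\Theta,\psi\ra+q\la\eta_1,2\vartheta'\psi'+\vartheta''\psi\ra .
\end{equation}
Quartic monomials containing $a$ obey \eqref{neg}. The others, except $|z|^4$, oscillate and are negligible after an integration by parts. So it remains to show that the last term of \eqref{test} is negligible. If $|\tau|<1$ this is clear, since $\psi$ decays exponentially.

Let $q=\bar z^2$. Up to exponentially small terms, $\psi$ is a multiple of $e^{i\xi_0|s|}$ on each side. On the right we must therefore estimate
\[
q\la V+\bar V,\mathsf w\ra,\qquad\mathsf w=(2i\xi_0\theta'+\theta'')e^{i\xi_0s}.
\]
The part with $\bar V$ is nonresonant. Indeed, $G$ is $O(\rho^{-10})$ where $\mathsf w$ is concentrated, so \eqref{V} gives
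\[
iq\la\bar V,\mathsf w\ra\equiv\frac d{d\rho}\,q\la\bar V,(2\lambda+\omega)^{-1}\mathsf w\ra\equiv0 .
\]
The part with $V$ sees only frequencies near $-\xi_0$. Choose $\tilde{\mathfrak n}\in C_0^\infty$ equal to $1/\mathfrak n(-\xi)$ near $\xi_0$. Then
\[
\la V,\mathsf w\ra=\la\mathfrak n(D)V,\tilde{\mathfrak n}(D)\mathsf w\ra+O(\rho^{-10}).
\]
Expanding $\tilde{\mathfrak n}$ at $\xi_0$ to high order shows that $\tilde{\mathfrak n}(D)\mathsf w=O(\mathsf s^2)+O_2(\rho^{-10})$. By Lemma \ref{inc} and the Cauchy--Schwarz inequality,
\[
\int_I|q\la V,\mathsf w\ra|\lA T^{-1/2}\,T^{-(1+3c)/2}.
\]
So this part is negligible too.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P4}]
Multiply \eqref{zeq} by $2\bar z$ and take real parts. The error term and the $c_1$ term obey \eqref{neg}. The term $\rho^{-1}\Re z^2$ is negligible after an integration by parts. The terms $a\bar z\la\eta_j,Y'\ra$ are negligible by Lemma \ref{avg}. Next,
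\[
\la\NN(s,u),Y\ra=\la\NN(s,z_1Y),Y\ra+z_1\la\eta_1,\Theta\ra+O(|z|^2\mm+\mm^2).
\]
By \eqref{zeq}, $|\dot z_1-\lambda z_2|\lA\rho^{-21/20}$, and by \eqref{mod}, $|\dot a|\lA\rho^{-1}$. So, modulo \eqref{neg}, both $z_2a^2$ and $z_2\la\NN(s,z_1Y),Y\ra$ are derivatives of functions of size $\lA\rho^{-3/2}$. By \eqref{fgr}, what remains is
\[
\frac d{d\rho}|z|^2\equiv-\frac2\lambda z_1z_2\la\eta_1,\Theta\ra=\frac1\lambda\Im\big(\bar z^2\la\eta_1,\Theta\ra\big)\equiv-\Gamma|z|^4 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P5}]
Put
\begin{gather*}
Q=\tfrac14\la L(L-1)\eta_1,\eta_1\ra+\tfrac14\la(L-1)\eta_2,\eta_2\ra,\\
\EE=Q+\sum_\pm\frac{\nu_\pm}8\|V^\pm\|_{L^4}^4 .
\end{gather*}
By \eqref{coer}, $Q\gtrsim\|\partial_s\eta\|_{L^2}^2$. Also $\|\eta\|_{L^4}\lesssim\sum_\pm\|V^\pm\|_{L^4}+\|\partial_s\eta\|_{L^2}$. So $\HH\lesssim\EE$ under (H3). In general, \eqref{orb1} and the Gagliardo--Nirenberg inequality give
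\[
\|V^\pm\|_{L^4}^4\lesssim(\epsilon+\|\partial_s\eta\|_{L^2})^3\|\partial_s\eta\|_{L^2},
\]
and so $\HH\lesssim\EE+C\epsilon^6$.

We compute $\dot Q$ from \eqref{eta}. The linear flow of $L$ conserves $Q$. The $b$ term is $O(|b|\mm^2)$. By \eqref{f} and Lemma \ref{avg}, the source $f$ contributes $\equiv C|z|^4$. The terms with $1/\rho$ give
\[
-\frac1{4\rho}\int\big(\eta_1'^2+3\eta_1''^2+3\eta_2'^2\big)+O(\mm^2/\rho)\le-\frac Q\rho+\frac{C\mm^2}\rho .
\]
By \eqref{split}, the nonlinear term is $\sum_\pm dF_2(V^\pm)X_{\ge2}(V^\pm)+O(\mm^3)$, with $m=\frac12\xi^2\omega^2$.

We now apply \eqref{dF} in case (b). Up to errors $\lA\rho^{-4/3}$,
\[
F=\frac{\nu_\pm}8\int|V|^4,\qquad dF\,\Lambda V=\frac{\nu_\pm}8\int\big(|V|^4-2|V|^2\Re V^2\big).
\]
Up to the same error, \eqref{V} gives $\frac d{d\rho}\int|V|^2\Im V^2=-2\int|V|^2\Re V^2$. So $\rho^{-1}\int|V|^2\Re V^2$ is negligible, and
\[
dF_2X_{\ge2}\equiv-\Big(\frac d{d\rho}+\frac1\rho\Big)\frac{\nu_\pm}8\int|V|^4 .
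\]
This proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P6}]
Let $\rho_1=\epsilon^{-1/5}$. In Cartesian coordinates the linearized flow grows at most like $t$ on $H^4\times H^3$. So for $t\le2\rho_1$, Duhamel's formula gives
\[
\phi=K+\alpha(t)K'+\Re\big(z_0e^{-i\lambda(t-t_0)}\big)Y+\eta^{\rm lin}+O(\epsilon^2t^4),
\]
together with the corresponding formula for $\partial_t\phi$. Here $\alpha$ is affine with coefficients $O(\epsilon)$, and $\eta^{\rm lin}=P_c\eta^{\rm lin}=O(\epsilon)$. On the hyperboloid $\rho=\rho_1$, for $|s|\le\rho_1^{1/2}$, we have $|x-s|+|t-\rho_1|\lesssim\la s\ra^2/\rho_1$. Pairing with $Y$, which is orthogonal to $K'$, gives
\[
z(\rho_1)=z_0e^{-i\lambda(\rho_1-t_0)}+O(\epsilon^{6/5}).
\]

For $\rho\ge\rho_1$ we have $\pp\lesssim\epsilon$, by Lemma \ref{orb} and \eqref{boot}. So \eqref{zeq} becomes
\[
\dot z+i\lambda z=\frac{\bar z}{2\rho}+\frac{ic_1a}\rho+ic_2a^2+ic_3z_1^2+O\big((\epsilon+\rho^{-1})\mm+\epsilon(\epsilon+\rho^{-1})^2\big).
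\]
None of the explicit terms oscillates like $e^{-i\lambda\rho}$. Multiply by $e^{i\lambda\rho}$ and integrate these terms by parts, using \eqref{mod}. By Proposition \ref{P1}, $\int_I\mm^2\lA\epsilon^2$ for $T\ge\rho_1$. Hence, for $\rho_1\le T\le\epsilon^{-2}$, the increment of $e^{i\lambda\rho}z$ over $I$ is
\[
\lA\epsilon T^{-1/2}+\epsilon^2T^{1/2}.
\]
The sum over dyadic $T$ between $\rho_1$ and $\epsilon^{-2+c}$ is $O(\epsilon^{1+c/3})$, since $\delta\ll c$.
\end{proof}

\begin{thebibliography}{KMMV}
\bibitem[BO]{BO} I. V. Barashenkov and O. F. Oxtoby, \emph{Wobbling kinks in $\phi^4$ theory}, Phys. Rev. E 80 (2009).
\bibitem[CDKP]{CDKP} G. Chen, G. Y. Diebou, A. Kairzhan and F. Pusateri, \emph{Global dynamics for the 1D quartic Klein-Gordon equation with an internal mode}, arXiv:2610.06456.
\bibitem[CLY]{CLY} G. Chen, Y. Li and Z. Yang, \emph{Asymptotic stability of moving kinks with an internal mode}, arXiv:2611.13279.
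\bibitem[CL]{CL} G. Chen and J. L\"uhrmann, \emph{Asymptotic stability of the sine-Gordon kink}, preprint (2024).
\bibitem[CGT]{CGT} J. Colliander, M. Grillakis and N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 62 (2009).
\bibitem[CM1]{CM1} S. Cuccagna and M. Maeda, \emph{Asymptotic stability of kink with internal modes under odd perturbation}, arXiv:2203.13468.
\bibitem[CM2]{CM2} S. Cuccagna and M. Maeda, \emph{The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$}, J. Funct. Anal. (2025).
\bibitem[DT]{DT} P. Deift and E. Trubowitz, \emph{Inverse scattering on the line}, Comm. Pure Appl. Math. 32 (1979).
\bibitem[De]{De} J.-M. Delort, \emph{Existence globale et comportement asymptotique pour l'\'equation de Klein-Gordon quasi lin\'eaire \`a donn\'ees petites en dimension 1}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).
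\bibitem[DM]{DM} J.-M. Delort and N. Masmoudi, \emph{Long-time dispersive estimates for perturbations of a kink solution of one-dimensional cubic wave equations}, Mem. Eur. Math. Soc. 1 (2022).
\bibitem[DS]{DS} J.-M. Delort and J. Szeftel, \emph{Long-time existence for small data nonlinear Klein-Gordon equations on tori and spheres}, Int. Math. Res. Not. (2004).
\bibitem[GP]{GP} P. Germain and F. Pusateri, \emph{Quadratic Klein-Gordon equations with a potential in one dimension}, Forum Math. Pi 10 (2022).
\bibitem[GV]{GV} J. Ginibre and G. Velo, \emph{On a class of nonlinear Schr\"odinger equations II}, J. Funct. Anal. 32 (1979).
\bibitem[HPW]{HPW} D. B. Henry, J. F. Perez and W. F. Wreszinski, \emph{Stability theory for solitary-wave solutions of scalar field equations}, Comm. Math. Phys. 85 (1982).
\bibitem[IT]{IT} M. Ifrim and D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi 11 (2023).
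\bibitem[Ka]{Ka} T. Kato, \emph{Positive commutators $i[f(P),g(Q)]$}, J. Funct. Anal. 96 (1991).
\bibitem[KK]{KK} E. Kopylova and A. I. Komech, \emph{On asymptotic stability of kink for relativistic Ginzburg-Landau equations}, Arch. Ration. Mech. Anal. 202 (2011).
\bibitem[KM]{KM} M. Kowalczyk and Y. Martel, \emph{Kink dynamics under odd perturbations for (1+1)-scalar field models with one internal mode}, arXiv:2203.04143.
\bibitem[KMM1]{KMM1} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space}, J. Amer. Math. Soc. 30 (2017).
\bibitem[KMM2]{KMM2} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes}, J. Eur. Math. Soc. 24 (2022).
\bibitem[KMMV]{KMMV} M. Kowalczyk, Y. Martel, C. Mu\~noz and H. Van Den Bosch, \emph{A sufficient condition for asymptotic stability of kinks in general (1+1)-scalar field models}, Ann. PDE 7 (2021).
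\bibitem[LLS]{LLS} H. Lindblad, J. L\"uhrmann and A. Soffer, \emph{Decay and asymptotics for the 1D Klein-Gordon equation with variable coefficient cubic nonlinearities}, arXiv:1907.09922.
\bibitem[LS1]{LS1} H. Lindblad and A. Soffer, \emph{A remark on asymptotic completeness for the critical nonlinear Klein-Gordon equation}, Lett. Math. Phys. 73 (2005).
\bibitem[LS2]{LS2} H. Lindblad and A. Soffer, \emph{Scattering for the Klein-Gordon equation with quadratic and variable coefficient cubic nonlinearities}, Trans. Amer. Math. Soc. 367 (2015).
\bibitem[LuS]{LuS} J. L\"uhrmann and W. Schlag, \emph{Asymptotic stability of the sine-Gordon kink under odd perturbations}, Duke Math. J. 172 (2023).
\bibitem[MM]{MM} N. S. Manton and H. Merabet, \emph{$\phi^4$ kinks: gradient flow and dynamics}, Nonlinearity 10 (1997).
\bibitem[PV]{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
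\bibitem[Sh]{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein-Gordon equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem[Si]{Si} I. M. Sigal, \emph{Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. 153 (1993).
\bibitem[SW]{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999).
\bibitem[St]{St} J. Sterbenz, \emph{Dispersive decay for the 1D Klein-Gordon equation with variable coefficient nonlinearities}, Trans. Amer. Math. Soc. 368 (2016).
\end{thebibliography}
\end{document}
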